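\documentclass[reqno,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tO}{\tilde O}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The Independence Number of the $H$-free Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the order of magnitude of the independence number of the $H$-free process for every strictly $2$-balanced graph~$H$, which settles a problem of Bohman and Keevash.
Our upper bound has the leading constant predicted by the binomial random graph.
A bound of this precision was previously known only for triangles, by work of Bohman and Keevash and of Fiz Pontiveros, Griffiths and Morris.
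As applications we improve, for every graph~$H$ that contains a cycle, Krivelevich's general lower bound on the Ramsey number~$R(H,k)$ and the general lower bound of Guo and Warnke on the online Ramsey number.
\end{abstract}

\section{Introduction}
Many probabilistic techniques were first developed to construct $H$-free graphs without large independent sets.
Such graphs give lower bounds on the Ramsey number~$R(H,k)$, the least~$n$ for which every $H$-free graph on $n$ vertices has an independent set of size~$k$.
In 1961 Erd\H{o}s~\cite{E} treated triangles by \emph{altering} a binomial random graph~$G_{n,p}$, and in 1995 Krivelevich~\cite{Kr} used alterations to prove
\begin{equation}\label{eq:Kr}
R(H,k)=\Omega\bigl((k/\log k)^{m_2(H)}\bigr)\quad\text{with}\quad m_2(H):=\max_{F\subseteq H,\ v_F\ge3}\frac{e_F-1}{v_F-2}
\end{equation}
for every graph~$H$ containing a cycle.
Guo and Warnke~\cite{GW} refined this approach so that it applies to online Ramsey games, and asked whether their online bound can be improved by means of the $H$-free process.
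For particular graphs much more than~\eqref{eq:Kr} is now known, notably for triangles~\cite{Kim,HHKP}, larger cliques~\cite{MaV,Br,OAI} and various cycles~\cite{MuV,CJMPS}.
These constructions rely on the structure of the forbidden graph, and to our knowledge~\eqref{eq:Kr} has remained the best bound that is valid for all~$H$.

The natural candidate for a general improvement is the \emph{$H$-free process}~\cite{ESW}.
Starting from $n$ isolated vertices, it repeatedly adds a uniformly random pair that creates no copy of~$H$, until no such pair is left.
It is usually studied for \emph{strictly $2$-balanced} graphs~$H$, meaning that $v_H,e_H\ge3$ and that only $F=H$ attains the maximum in~\eqref{eq:Kr}.
In 2010 Bohman and Keevash~\cite{BK} analyzed an initial part of the process for all such~$H$, and singled out two problems: to bound its final size, and to bound its independence number.
Their conjecture on the first problem was proved very recently~\cite{Deg}.
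For the second problem, an upper bound of the expected order is known for cliques, for cycles, and for graphs satisfying an additional density condition~\cite{B,BK}.
That condition fails, for example, for $K_{3,3}$ and $K_{2,t}$.
The expected leading constant has been obtained only for $H=K_3$, by Bohman and Keevash~\cite{BK2} and by Fiz Pontiveros, Griffiths and Morris~\cite{FGM}.
An analysis of similar precision for other graphs is proposed in~\cite[Section~8]{BK2}.

In this paper we prove the upper bound with the expected leading constant for \emph{every} strictly $2$-balanced graph (see Section~\ref{sec:main}).
This improves~\eqref{eq:Kr} for all graphs containing a cycle, and it answers the question of Guo and Warnke (see Section~\ref{sec:app}).

\subsection{Independent sets in the $H$-free process}\label{sec:main}
Let $\aut(H)$ denote the number of automorphisms of~$H$, and set
\begin{equation}\label{eq:p}
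r:=e_H-1,\qquad p:=\Bigl(\frac{\aut(H)}{2e_Hn^{v_H-2}}\Bigr)^{1/r},\qquad \rho:=p\,\bigl(\log(1/p)\bigr)^{1/r}.
\end{equation}
To motivate these parameters, note that a pair of vertices of~$G_{n,tp}$ completes no copy of~$H$ with probability about~$e^{-t^r}$.
At density $tp\approx\rho$ such pairs are no more numerous than the edges, so the process should come to a halt there.
Our main result says that whp\footnote{We write whp (with high probability) for probability tending to one as $n\to\infty$. Logarithms are natural.} its independent sets are asymptotically no larger than those of~$G_{n,\rho}$.

\begin{theorem}[Independence number]\label{thm:main}
Let $H$ be strictly $2$-balanced. Then whp the final graph~$G$ of the $H$-free process satisfies
\[
\alpha(G)\le(2+o(1))\frac{\log(n\rho)}{\rho}
\qquad\text{and}\qquad
\alpha(G)=\Theta\Bigl(n^{1/m_2(H)}(\log n)^{1-1/(e_H-1)}\Bigr).
\]
\end{theorem}
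\noindent
For $H=K_3$ the first estimate is the bound $(1+o(1))\sqrt{2n\log n}$ of~\cite{BK2,FGM}.
The upper bound is the substance of the theorem, and its proof uses no earlier results on the process.
The lower bound is a short deduction from~\cite{Deg}, and it does not give the constant~$2$.

For online games we need the following analogue of the alteration tool~\cite[Theorem~1]{GW}. Its density exceeds the range of alterations by a factor of order~$(\log n)^{1/r}$.

\begin{theorem}[Edge distribution]\label{thm:dist}
Let $H$ be strictly $2$-balanced. There is a constant $c_1=c_1(H)>0$ such that, with $\rho_0:=c_1p(\log n)^{1/r}$, the $H$-free process whp passes through a graph with the following property.
For $20(\log n)/\rho_0\le k\le(\log n)^2/\rho_0$, every $k$-vertex set spans at least $\rho_0k^2/7$ and at most $\rho_0k^2$ edges.
\end{theorem}

The obstacle to both theorems is that one new edge can rule out many of the pairs still available inside a given set~$I$.
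The usual martingale inequalities are then too weak for a union bound over all~$I$.
As in~\cite{B,BK}, we treat these large steps separately, but we do so without any case analysis of~$H$.
Steps whose effect is spread over many vertices are also visible in a small random subset of~$I$, so they are controlled by a much cheaper union bound.
Steps whose effect is concentrated at one vertex are so unlikely that, by convexity of $t\mapsto t^r$, they cost more than they gain.

\section{Applications to Ramsey numbers and games}\label{sec:app}
If $H$ contains a cycle, then a minimal subgraph $H_0\subseteq H$ attaining the maximum in~\eqref{eq:Kr} is strictly $2$-balanced, and $H_0$-free graphs are $H$-free.
The two theorems of this section therefore improve the bounds of~\cite{Kr,GW} by the factor $(\log k)^{1/(v_{H_0}-2)}$ for every such~$H$.

\subsection{Graph Ramsey Numbers}
\begin{theorem}[Ramsey numbers]\label{thm:ramsey}
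If $H$ is strictly $2$-balanced, then as $k\to\infty$ we have
\[
R(H,k)\ge(1-o(1))\Bigl(\frac{k}{2(m_2(H)-1)\log k}\Bigr)^{m_2(H)}\Bigl(\frac{\aut(H)\log k}{2e_H}\Bigr)^{1/(v_H-2)}.
\]
\end{theorem}
\begin{proof}
Fix $\delta>0$, and choose $n$ such that $p=(2+\delta+o(1))(m_2(H)-1)(\log k)^{1-1/r}/k$.
Then $\log(1/p)\sim\log k$ and $\log(n\rho)\sim(m_2(H)-1)\log k$, so Theorem~\ref{thm:main} gives $R(H,k)>n$ for large~$k$.
Now solve~\eqref{eq:p} for~$n$, using $m_2(H)=r/(v_H-2)$, and let $\delta\to0$.
\end{proof}

\subsection{Online Ramsey Game}
In each turn of this game Builder draws a new edge on an infinite vertex set, and Painter colors it red or blue.
The \emph{online Ramsey number}~$\tilde r(H,k)$ is the least number of turns in which Builder can force a red~$H$ or a blue~$K_k$.
Guo and Warnke~\cite{GW} proved $\tilde r(H,k)=\Omega(k\cdot(k/\log k)^{m_2(H)})$, extending the triangle case due to Conlon, Fox, Grinshpun and He~\cite{CFGH}.

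\begin{theorem}[Online Ramsey numbers]\label{thm:online}
If $H$ is strictly $2$-balanced, then as $k\to\infty$ we have $\tilde r(H,k)=\Omega\bigl(k\cdot(k/\log k)^{m_2(H)}(\log k)^{1/(v_H-2)}\bigr)$.
\end{theorem}
\noindent
As in~\cite{CFGH,GW}, Painter ignores a vertex until its degree is large. She then assigns it a random position in a graph that was constructed before the game.

\begin{proof}
Set $L:=\lfloor k/100\rfloor$, and let $n$ be maximal with $20(\log n)/\rho_0\le2L$.
Then $k=O((\log n)/\rho_0)$, and it suffices to prove $\tilde r(H,k)>\lfloor Ln/4\rfloor$.
Fix an $H$-free graph~$\Gamma$ as in Theorem~\ref{thm:dist}.
If $|S|\le L$, then fewer than $L$ vertices outside~$S$ have $5\rho_0L$ or more neighbors in~$S$.
Indeed, otherwise some set of $2L$ vertices would span more than $\rho_0(2L)^2$ edges.

At the end of the turn in which a vertex reaches degree~$L$, Painter labels it by a uniformly random unused vertex of~$\Gamma$.
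She colors an edge red if both ends are already labeled and their labels are adjacent, and blue otherwise.
The red graph is thus $H$-free, and at most $n/2$ labels are used in $\lfloor Ln/4\rfloor$ turns.

When a vertex $u$ is about to be labeled, let $S_u$ be the set of labels of its current neighbors, so that $|S_u|\le L$.
Call $u$ \emph{exceptional} if its label has at least $5\rho_0L$ neighbors in~$S_u$.
This has conditional probability at most $2L/n$.
Hence, against any strategy of Builder, with positive probability at most $L$ vertices are exceptional.

Suppose that in this case there is a blue~$K_k$. All its vertices are labeled, so it contains a set~$K$ of $\lceil k/2\rceil$ labeled non-exceptional vertices.
If two vertices of~$K$ have adjacent labels, then the blue edge between them was drawn before the later one, say~$u$, received its label.
The other label therefore lies in~$S_u$.
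It follows that the labels of~$K$ span at most $5\rho_0L|K|<\rho_0|K|^2/7$ edges of~$\Gamma$, a contradiction.
\end{proof}

\section{Proof of main results Theorems~\ref{thm:main} and~\ref{thm:dist}}\label{sec:proof}
From now on $H$ is a fixed strictly $2$-balanced graph and $n$ is large. The notation $\tO(\cdot)$ hides constant powers of~$\log n$.
Write $w(F):=n^{v_F}p^{e_F}$, so that $w(K_2)=n^2p$ and $w(H)=\Theta(n^2p)$.
Since $m_2(H)>1$ and $H$ is strictly $2$-balanced, there is $\gamma=\gamma(H)>0$ such that $np\ge n^\gamma$, $1/p\ge n^\gamma$ and
\begin{equation}\label{eq:bal}
w(F)\ge n^{\gamma}\cdot n^2p\qquad\text{for all $F\subsetneq H$ with $v_F\ge2$ and $F\ne K_2$.}
\end{equation}
In particular $H$ has minimum degree at least two, since deleting a vertex of smaller degree would give a subgraph with $w(F)=O(n)$.
Fix $\eps\in(0,\gamma/4)$, set
\[
q=q(t):=e^{-t^r},\qquad y=y(t):=q(t)/p,\qquad \eta:=n^{-\eps/4},
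\]
and define $T=\Theta((\log n)^{1/r})$ by $y(T)=n^\eps$.

A non-edge is \emph{open} if adding it creates no copy of~$H$.
We run the process in continuous time, selecting each open pair at rate~$1/y(t)$.
This does not affect the distribution of the sequence of edges.
Let $G(t)$ be the graph at time~$t$, and let $O(t)$ be its set of open pairs.
For $h\in O(t)$, let $C_h$ be the set of open pairs $g\ne h$ that the selection of~$h$ would \emph{close}, i.e., for which $G(t)+g+h$ contains~$H$.
Note that $g\in C_h$ if and only if $h\in C_g$.
All that we need to know about the process is collected in the next theorem, which is proved in Section~\ref{sec:track}.

\begin{theorem}[Tracking tool]\label{thm:track}
There is $c_0=c_0(H,\eps)\in(0,\eps/4)$ such that whp the following holds for all $t\le T$.
\begin{enumerate}
\item[(i)] Every open $h$ has $|C_h|=(rt^{r-1}\pm\eta)y$, and each vertex outside~$h$ lies in at most $\eta^2y$ pairs of~$C_h$.
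\item[(ii)] Distinct open pairs $g,h$ satisfy $|C_g\cap C_h|\le\eta^2y$.
\item[(iii)] Every $\cP\subseteq O(t)$ with maximum degree at most $n^{c_0}y$ satisfies $\sum_{h\in O(t)}|C_h\cap\cP|^2\le n^{-c_0}y^2|\cP|$.
\end{enumerate}
Moreover, whp any two vertices have at most $n^{1-\gamma/3}p$ common neighbors in $G(T)\cup O(T)$.
\end{theorem}

The key step is to show that the number of edges in a vertex set has a Poisson-type lower tail.

\begin{lemma}\label{lem:tail}
There is an event~$\cG$, which holds whp, with the following property.
Uniformly for all $\lambda\in(0,1]$, all $T'\le T$, and all vertex sets~$I$ of size $1/p\le k\le(\log n)^2/p$, we have (with $0^0=1$)
\[
\E\Bigl[(1-\lambda)^{e(G(T')[I])}\,\one_{\cG}\Bigr]\le\exp\Bigl(-\lambda pT'\tbinom k2+o(k)\Bigr).
\]
\end{lemma}

\begin{proof}
Set $c:=c_0/10$. All random variables below are stopped as soon as one of (i)--(iii) fails, and $I$ always denotes a set of size~$k$ in the stated range.

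Initially all vertices of~$I$ are \emph{alive}, and $\cP=\cP(t)$ denotes the set of open pairs between alive vertices.
Whenever a vertex has degree at least $n^cy$ in~$\cP$, we \emph{discard} it, one vertex at a time.
Give each pair the weight $1/y$, and let
\[
W:=|\cP|/y\qquad\text{and}\qquad \varphi_h:=|(C_h\cup\{h\})\cap\cP|/y .
\]
Thus $W$ is the rate at which pairs of~$\cP$ are selected, with $W(0)=p\binom k2$ and $W\le kn^c$.
Between jumps $W$ grows at rate $rt^{r-1}W$.
It drops by~$\varphi_h$ when $h$ is selected, and by at least~$n^c$ when a vertex is discarded.
By (i), (iii) and $1/y\le\eta^4$ we have
\begin{equation}\label{eq:phi}
\varphi_h\le rt^{r-1}+2\eta,\qquad \frac1y\sum_h\varphi_h=(rt^{r-1}\pm2\eta)W,\qquad \frac1y\sum_h\varphi_h^2\le3n^{-c_0}W,
\end{equation}
where $h$ ranges over~$O(t)$. The same estimates hold with $\cP$ replaced by any of its subsets.

\begin{claim}\label{cl:discard}
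Whp, for all~$I$, we have $W\le p\binom k2+kn^{-c}$ at all times $t\le T$, and the total weight lost by discarding vertices is at most $2kn^{-c}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:discard}]
Fix $A\subseteq I$. Let $W_A$ be the weight of the pairs of~$\cP$ that meet~$A$.
Let $V_A$ be $W_A$ plus the weight that $W_A$ has so far lost by discarding vertices.
Set $b:=n^{2c}$. Using $e^{-x}-1\le-x+x^2$ for $x\ge0$ and~\eqref{eq:phi}, the drift of $e^{bV_A}$ is at most $e^{bV_A}$ times
\[
2b\eta W_A+3b^2n^{-c_0}W_A\le5kn^{5c-c_0}=o(k/T).
\]
By the maximal inequality for nonnegative supermartingales, the probability that $V_A$ ever exceeds $V_A(0)+kn^{-c}$ is thus at most $\exp(-kn^c+o(k))$.
For each~$k$ there are at most $(2n)^k$ choices of~$(I,A)$, so whp this happens for none of them.

Taking $A=I$ gives the first assertion.
Now let $A$ be the set of discarded vertices, and let $\ell\ge|A|n^c$ be the weight lost.
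Then $\ell\le V_A(T)\le|A|kp+kn^{-c}\le\ell/2+kn^{-c}$, as required.
\end{proof}

Call an open pair $h$ \emph{wide} if at least $y/\log n$ pairs of $C_h\cap\cP$ are disjoint from~$h$.

\begin{claim}\label{cl:wide}
Whp, for all~$I$, at most $m:=kn^{-c}(\log n)^2$ edges of $G(T)$ were wide when they were selected.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:wide}]
Set $\pi:=n^{-c}$. A \emph{record} is a set $I'$ of at most $2\pi k$ vertices, together with a number $j_u\in\{0,\dots,n^2\}$ for each $u\in I'$.
Given a record, let $\cP'$ be the set of open pairs inside $\{u\in I':j_u>e(G(t))\}$.
We \emph{mark} the selection of~$h$ if, just before it, $\cP'$ has maximum degree at most $n^cy$ and $|C_h\cap\cP'|\ge\pi^2y/(2\log n)$.
The degree condition implies $|\cP'|\le ky$, so by~(iii) marked selections occur at rate $\tO(kn^{4c-c_0})=o(m/T)$.
The probability that at least $m/2$ of them occur is therefore at most~$e^{-m}$.
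There are only $e^{O(\pi k\log n)}=e^{o(m)}$ records, so whp every record has fewer than $m/2$ marked selections.

Suppose that more than $m$ edges were wide for some~$I$.
Form $I'\subseteq I$ by keeping each vertex independently with probability~$\pi$.
For a wide edge~$h$, the pairs of $C_h\cap\cP$ disjoint from~$h$ form a graph with at least $y/\log n$ edges and, by~(i), maximum degree at most~$\eta^2y$.
By Chebyshev's inequality, with probability $1-o(1)$ at least $\pi^2y/(2\log n)$ of these pairs lie inside~$I'$.
So there is a choice of~$I'$ with $|I'|\le2\pi k$ for which this holds for at least $m/2$ wide edges.
Let $j_u$ be the number of edges selected before $u$ was discarded, with $j_u:=n^2$ if $u$ stays alive.
Just before each selection, $\cP'$ is then the set of pairs of~$\cP$ inside~$I'$.
This record has at least $m/2$ marked selections, a contradiction.
\end{proof}

Let $\cG$ be the event that the conclusions of Theorem~\ref{thm:track} and of both claims hold.

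Call an open pair $h$ \emph{tall} if some vertex~$u$ lies in at least $y/\log n$ pairs of $C_h\cap\cP$.
If the same vertex~$u$ served for $j:=\lceil2n^c\log n\rceil$ pairs~$h$, then by~(ii) its degree in~$\cP$ would be at least $jy/\log n-j^2\eta^2y>n^cy$, which is impossible.
So at any time there are $\tO(kn^c)$ tall pairs.
By convexity $rt^{r-1}(T-t)\le T^r-t^r$, and hence~\eqref{eq:phi} yields the crucial estimate
\begin{equation}\label{eq:tall}
\frac1y\sum_{h\text{ tall}}e^{(T-t)\varphi_h}\le\tO(kn^c)\cdot\frac{e^{T^r-t^r}}{y(t)}=\frac{\tO(kn^c)}{y(T)}=\tO(kn^{c-\eps}).
\end{equation}
If $h$ is neither wide nor tall, then $\varphi_h\le4/\log n$, and so $T\varphi_h\le1$.

We are now ready to define the main supermartingale.
Let $Y(t)$ be the number of pairs selected from~$\cP$ by time~$t$.
Let $\Lambda(t)$ be the sum of $(T'-s)\cdot(\text{drop of $W$ at time~$s$})$ over all times $s\le t$ at which a vertex is discarded or a wide pair is selected.
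For $t\le T'$ put
\[
b:=\lambda(T'-t)\qquad\text{and}\qquad Z:=(1-\lambda)^{Y}\exp(-bW-\lambda\Lambda).
\]
The exponential factor is unchanged when a vertex is discarded or a wide pair is selected, and any other selection multiplies it by $e^{b\varphi_h}$.
Since $(1-\lambda)e^x-1\le(e^x-1)-\lambda$ for $x\ge0$, the drift of~$Z$ is at most $Z$ times
\[
\lambda W-brt^{r-1}W-\lambda W+\frac1y\sum_{h\text{ not wide}}\bigl(e^{b\varphi_h}-1\bigr).
\]
We use~\eqref{eq:tall} for the tall pairs, and $e^x-1\le x+x^2$ with~\eqref{eq:phi} for the others. This bounds the last expression by
\[
2b\eta W+3b^2n^{-c_0}W+\tO(kn^{c-\eps})=o(k/T).
\]
Hence $\E[Z(T')\one_{\cG}]\le Z(0)e^{o(k)}=\exp(-\lambda pT'\binom k2+o(k))$.
On~$\cG$ the two claims give $\Lambda(T')=\tO(kn^{-c})=o(k)$.
Since $Y(T')\le e(G(T')[I])$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k:=\lceil(2+\eps)\log(np)/(pT)\rceil$.
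By Lemma~\ref{lem:tail} with $\lambda=1$ and $T'=T$, the probability that $\cG$ holds and $G(T)$ has an independent set of size~$k$ is at most
\[
\tbinom nk\exp\Bigl(-pT\tbinom k2+o(k)\Bigr)\le(enp)^k\,(np)^{-(1+\eps/2)(k-1)}e^{o(k)}=o(1).
\]
Since $G(T)\subseteq G$ and $T^r=\log(1/p)-\eps\log n$, the upper bound follows by letting $\eps\to0$.

For the lower bound we argue as Warnke~\cite{W} did for cycles.
By~\cite[Theorem~1.1]{Deg}, whp $G$ has maximum degree at most $\Delta:=Cn\rho$, where $C=C(H)$.
Since $G\subseteq G(T)\cup O(T)$, by Theorem~\ref{thm:track} whp each neighborhood spans at most $\Delta^2/f$ edges, where $f:=n^{\gamma/3}$.
Alon, Krivelevich and Sudakov~\cite{AKS} proved that graphs with these two properties have chromatic number $O(\Delta/\log f)$.
Thus $\alpha(G)=\Omega((\log n)/\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Take $\eps:=\gamma/5$, define $T_0\le T$ by $q(T_0)=n^{-c/2}$, and set $\rho_0:=pT_0$.
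Fix a $k$-vertex set~$I$, and let $\mu:=\rho_0\binom k2\ge10(k-1)\log n$.
By Lemma~\ref{lem:tail} with $\lambda=1/2$, the probability that $\cG$ holds and $e(G(T_0)[I])\le\mu/3$ is at most $2^{\mu/3}e^{-\mu/2+o(k)}\le e^{-\mu/4}$.

Up to time $T_0$ we have $k<n^cy$, so no vertex is discarded, and edges appear inside~$I$ at rate~$W$.
While the bound on~$W$ from Claim~\ref{cl:discard} holds, their number is dominated by a Poisson variable of mean $(1+o(1))\mu$.
So the probability that $\cG$ holds and $e(G(T_0)[I])\ge2\mu$ is also at most $e^{-\mu/4}$.
As $e^{-\mu/4}\le n^{-2k}$, a union bound completes the proof.
\end{proof}

\section{Proof of tracking tool Theorem~\ref{thm:track}}\label{sec:track}
For an open pair~$g$ set $\theta_g:=|C_g|/y-rt^{r-1}$.
Let $\tau$ be the first time at which $|\theta_g|\ge\eta$ for some open~$g$, or $|C_g\cap C_h|\ge\eta^2y$ for some distinct open~$g,h$.
Set $\tau:=T$ if there is no such time up to~$T$.

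We first show that many extension counts follow their expected trajectories until time~$\tau$.
These counts imply that the linear operators driving~$\theta$ are close to simple averages.
The equation for the averages is stable, which forces $\theta$ to be much smaller than~$\eta$, even at time~$\tau$.
Extension variables of this kind were introduced in~\cite{BK}.
The idea that errors average out along long chains of $H$-copies comes from the treatment of triangles in~\cite{BK2,FGM}; here it takes the form of a spectral estimate.

\subsection{Crude upper bounds}
A \emph{template} is a fixed graph~$J$ with an independent set~$R$ of \emph{roots}, in which each edge is labeled \emph{present} or \emph{open}.
Given an injection $\phi:R\to[n]$, an \emph{embedding} at time~$t$ is an injection $\psi:V(J)\to[n]$ that extends~$\phi$, maps present edges into~$G(t)$, and maps open edges into~$O(t)$.
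For $R\subseteq B\subseteq V(J)$ let
\[
S_B:=n^{|B\setminus R|}p^{a}q^{b},
\]
where $B$ spans $a$ present and $b$ open edges.
Write $S_J:=S_{V(J)}$, and let $X_J$ be the number of embeddings divided by~$S_J$.
The next lemma uses the familiar moment method for upper tails, see~\cite{JOR}.

\begin{lemma}\label{lem:crude}
For every template~$J$, whp for all $\phi$ and all $t\le\tau$ the number of embeddings is at most $n^{o(1)}\max_{R\subseteq B\subseteq V(J)}S_J/S_B$.
\end{lemma}
\begin{proof}
We first show that $\E X_U(\sigma)=\tO(1)$ for every template~$U$ and every stopping time $\sigma\le\tau$.
Set $x_g:=\one_{\{g\in G(t)\}}/p$ and $o_g:=\one_{\{g\in O(t)\}}/q$.
For a fixed injection~$\psi$ consider
\[
Z:=\prod_{f\text{ present}}\bigl(x_{\psi(f)}+(T+1-t)o_{\psi(f)}\bigr)\prod_{f\text{ open}}o_{\psi(f)}.
\]
Suppose that $Z>0$ and $t<\tau$. Let $A$ be the set of currently open pairs of~$\psi(U)$, and suppose that $a$ of them are labeled present.
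Between jumps $\log Z$ has derivative $|A|rt^{r-1}-a/(T+1-t)$.
Each of those $a$ pairs is selected at rate~$1/y$, which multiplies $Z$ by at most $y/(T+1-t)$.
Selecting a pair of $\bigcup_{g\in A}C_g$ makes $Z$ zero, and by definition of~$\tau$ this happens at rate $|A|rt^{r-1}\pm O(\eta)$.
So the drift of~$Z$ is at most $O(\eta)Z$, and $\E Z(\sigma)\le2(T+1)^{e_U}$.
Averaging over~$\psi$ gives $\E X_U(\sigma)=\tO(1)$.

Now fix~$\phi$, a constant $\zeta>0$ and an integer~$m$.
The union of $m$ embeddings of~$J$ is an embedding of one of $O(1)$ templates~$U$.
Adding the $m$ copies one at a time shows that $S_U\le(\max_BS_J/S_B)^m$.
Hence $(X_J\min_BS_B)^m=O(\sum_UX_U)$.
Let $\sigma$ be the first time at which $X_J\min_BS_B\ge n^\zeta$, or $\tau$ if that is earlier.
By Markov's inequality at time~$\sigma$, the value $n^\zeta$ is reached with probability $\tO(n^{-\zeta m})$.
For large~$m$ this allows a union bound over~$\phi$.
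\end{proof}

\subsection{Regular templates}
We may declare some pairs of roots to be \emph{root pairs}, and we write $J^+$ for $J$ together with these pairs.
We only consider $\phi$ and $t$ for which the images of the root pairs are open.
A template is \emph{regular} if it has the following three properties.
\begin{enumerate}
\item[(R1)] $S_B=\Omega(n^\eps)$ for all $R\subsetneq B\subseteq V(J)$ and $t\le T$.
\item[(R2)] If $D\subseteq V(J)\setminus R$ is connected and $|D|\le v_H$, then $n^{|D|}p^{e(J[D\cup R])}=\Omega(1)$, and any two roots with neighbors in~$D$ form a root pair.
\item[(R3)] Every copy of $H$ in $J$ has at least two open edges.
\end{enumerate}
Let $J^f$ be obtained from~$J$ by relabeling a present edge~$f$ as open. If $J$ is regular, then so is~$J^f$.

\begin{lemma}\label{lem:overlap}
For every regular template~$J$, whp for all $\phi$ and $t\le\tau$ each of the following two quantities is at most $n^{-\eps+o(1)}S_J$.
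\begin{enumerate}
\item[(a)] The number of embeddings with prescribed values on a given set $B_0\supsetneq R$, even if the edges inside~$B_0$ are disregarded.
\item[(b)] For any given pair~$h$, the number of embeddings $\psi$ for which $G(t)\cup\psi(J^+)+h$ contains a copy $H'\not\subseteq\psi(J^+)$ of~$H$ that has an edge in $\psi(J)$ and at least two edges in $\psi(J^+)+h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (R1) and Lemma~\ref{lem:crude} with root set~$B_0$.

For (b), fix one of the $O(1)$ ways in which $H'$, $h$ and $\psi(J^+)$ can intersect, and identify $J$ with its image.
Regard $J\cup H'$ as a template rooted at $R\cup h$, in which the new edges are present and edges between roots are dropped.
By Lemma~\ref{lem:crude} it has at most
\[
n^{o(1)}\max_{B\supseteq R\cup h}\frac{S_J}{S_{B\cap V(J)}}\cdot\frac{w(H')}{w(F_B)}
\]
embeddings, where $F_B$ consists of the vertices of~$H'$ in $V(J)\cup B$ and the edges of~$H'$ that lie in~$J$ or inside~$B$.
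Note that $F_B$ has at least two edges.
By~\eqref{eq:bal} and~(R1), it therefore suffices to exclude the case in which $F_B=H'$ and $B\cap V(J)=R$.

In that case, let $D$ be a component of the subgraph of $H'$ induced by its vertices in $V(J)\setminus R$.
It exists since $H'$ has an edge in~$J$.
As $D\cap B=\emptyset$, every edge of~$H'$ meeting~$D$ belongs to $J[D\cup R]$.
By~(R2) we get $w(H'-D)=O(w(H'))$, so by~\eqref{eq:bal} the graph $H'-D$ has at most two vertices.
Each of them has a neighbor in~$D$, since $H$ has minimum degree at least two, and is thus a root.
By~(R2) it follows that $H'\subseteq J^+$, a contradiction.
\end{proof}

For an open edge $f$ of~$J$, let $X_J[f]:=S_J^{-1}\sum_\psi\theta_{\psi(f)}$, where the sum is over all embeddings.

\begin{lemma}\label{lem:count}
Let $J$ be a regular template with $a$ present edges. Whp, for all $\phi$ and $t\le\tau$, we have
\begin{equation}\label{eq:ode}
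X_J(t)=\one_{\{a=0\}}+\int_0^t\Bigl(\sum_{f\text{ present}}X_{J^f}-\sum_{f\text{ open}}X_J[f]\Bigr)ds+O(n^{-\eps/3}),
\end{equation}
and consequently $X_J(t)=t^a+\tO(\eta)$.
\end{lemma}
\begin{proof}
Fix~$\phi$. We stop at time~$\tau$, or earlier if a root pair ceases to be open or one of the bounds of Lemmas~\ref{lem:crude} and~\ref{lem:overlap} used below fails.
We disregard jumps caused by selecting a root pair, since nothing is asserted after such a selection.
By (R1) and Lemma~\ref{lem:crude}, the variables $X_J$ and $X_{J^f}$ are at most $n^{o(1)}$.

We first compute the drift. Between jumps, each open edge of~$J$ contributes $rt^{r-1}X_J$ to the derivative of~$X_J$.
By definition of~$\tau$, an embedding $\psi$ is destroyed at rate $\sum_{f\text{ open}}(rt^{r-1}+\theta_{\psi(f)})+O(\eta^2)$.
A new embedding arises from an embedding~$\psi$ of some~$J^f$ when $\psi(f)$ is selected, unless this closes another pair of~$\psi(J)$.
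In that exceptional case there is a copy~$H'$ of~$H$ which consists of these two open pairs and edges of~$G(t)$.
It contains no root pair, so $H'\not\subseteq\psi(J^+)$ by~(R3), and Lemma~\ref{lem:overlap}(b) applies to~$J^f$.
Since $S_{J^f}=yS_J$, the drift of $X_J$ equals the integrand in~\eqref{eq:ode} up to an error of $n^{-\eps/2+o(1)}$.

Next we bound the jumps. Suppose that selecting $h$ creates or destroys an embedding~$\psi$.
Then either $h\in\psi(J)$, or $h\notin\psi(J^+)$ closes a pair of~$\psi(J)$.
By Lemma~\ref{lem:overlap} all jumps of~$X_J$ are thus at most $n^{-\eps+o(1)}$.
Their absolute values accumulate at expected rate at most $n^{o(1)}$, so the predictable quadratic variation is at most $n^{-\eps+o(1)}$ too.
Freedman's inequality~\cite{F} (see~\cite[Appendix~B]{SW} for continuous time) says that a martingale with jumps at most~$b$ and predictable quadratic variation at most~$V$ ever deviates by~$x$ with probability at most $2\exp(-x^2/(2V+2bx))$.
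Taking $x=n^{-\eps/3}$ and a union bound over~$\phi$ proves~\eqref{eq:ode}.

Finally, $|X_J[f]|\le\eta X_J$ before time~$\tau$, so the last assertion follows by induction on~$a$.
\end{proof}

We need three kinds of regular templates. Fix an even integer $M\ge v_H+4/\eps$.

\medskip\noindent\emph{Paths.}
A single edge rooted at one end is regular, and so is a path of $M$ open edges rooted at both ends (with no root pair).
This follows at once from $nq\ge np\ge n^\gamma$ and $\gamma M\ge 4$.
In particular, until time $\tau$ every vertex has degree $(1+\tO(\eta))nq$ in~$O(t)$.

\medskip\noindent\emph{Single copies.}
For an oriented edge $f$ of~$H$ and a nonempty set $\Sigma\subseteq E(H)\setminus\{f\}$, let $J_{f,\Sigma}$ be $H-f$ with root pair~$f$, where exactly the edges in~$\Sigma$ are open.
For $B\subseteq V(H)$ let $s(B):=n^{|B\setminus f|}p^aq^b$, where $B$ spans $a$ present and $b$ open edges.
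Let $s_0(B)$ be the same expression with $q$ replaced by~$p$, so that $s_0(B)=w(H[B])/w(H[B\cap f])$.
For $B\not\subseteq f$ this ratio is $\Omega(n^\gamma)$ by~\eqref{eq:bal}, unless $B=V(H)$, in which case it is~$\Theta(1)$.
Since $\Sigma\neq\emptyset$ and $q/p\ge n^\eps$, we obtain
\begin{equation}\label{eq:step}
s(B)=\Omega(n^\eps)\quad\text{and}\quad s_0(B)=\Omega(1)\qquad\text{whenever }B\not\subseteq f,
\end{equation}
while $s(B)=s_0(B)=1$ for $B\subseteq f$. Hence $J_{f,\Sigma}$ is regular.

\medskip\noindent\emph{Chains.}
Fix also an edge $f'\in\Sigma$, and take labeled copies $H_1,\dots,H_M$ of~$H$.
Glue $H_i$ to $H_{i+1}$ along~$f'$ for odd~$i$ and along~$f$ for even~$i$.
Call the shared edge~$g_i$, and label it open.
The root pairs $g_0$ and $g_M$ are the copies of~$f$ in $H_1$ and~$H_M$.
The set $Z:=f\cap f'$ has at most one vertex, and it lies in all the~$g_i$, which are otherwise disjoint.

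\begin{claim}\label{cl:chain}
This chain is a regular template.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:chain}]
For a vertex set $B$ let $s_i(B):=s(B\cap V(H_i))$, computed in $H_i$ with root pair~$g_{i-1}$ and with $g_i$ open.
Since $S_B$ is multiplicative over the components of $B\setminus R$, it suffices to check (R1) for $B=D\cup R$ with $D$ connected.

If $D$ has no neighbor in $g_M\setminus Z$, then $S_B=\prod_is_i(D\cup g_0)$, and \eqref{eq:step} gives both (R1) and~(R2).
The same holds by symmetry if $D$ has no neighbor in $g_0\setminus Z$.
Otherwise $D$ meets $g_i\setminus Z$ for all $0<i<M$.
Then $|D|>v_H$, and $S_B\ge n^{-2}\prod_is_i(B)=\Omega(n^{\eps M-2})$.

For (R3), suppose that a copy $H'$ of~$H$ has vertices strictly on both sides of some~$g_i$, and let $D$ be the set of those on the side of~$H_M$.
Multiplying the bounds on~$s_0$ for $H_{i+1},\dots,H_M$ gives $w(H'-D)=O(w(H'))$, so $H'-D$ has at most two vertices.
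One of them lies strictly on the other side and thus has degree at most one in~$H'$, a contradiction.
Hence $H'=H_i$ for some $1<i<M$, and $H'$ contains the open edges $g_{i-1}$ and~$g_i$.
\end{proof}

\subsection{Spectral estimates}
Given $f$, $\Sigma$ and an arbitrarily oriented edge $f'\in\Sigma$, we define a matrix $A=A_{f,f',\Sigma}$ indexed by the ordered open pairs.
Its entry $A(g,g')$ is the number of embeddings of $J=J_{f,\Sigma}$ with $f\mapsto g$ and $f'\mapsto g'$, divided by~$S_J$.
Thus $X_J[f']=(A\theta)(g)$ when the root pair is mapped to~$g$.

We compare $A$ with an averaging matrix $P=P_{f,f'}$.
If $f\cap f'=\emptyset$, then all entries of~$P$ equal $1/(n^2q)$.
If $f\cap f'=\{z\}$, then $P(g,g'):=1/(nq)$ when $f\mapsto g$ and $f'\mapsto g'$ agree on~$z$, and $P(g,g'):=0$ otherwise.
Finally, let $Q$ be the $n\times n$ adjacency matrix of~$O(t)$ divided by~$nq$, and let $\Pi$ be the $n\times n$ matrix with all entries~$1/n$.
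Set $c_0:=\eps/(5M)$.

\begin{lemma}\label{lem:spec}
Whp, for all $t\le\tau$, the matrices $A-t^{r-|\Sigma|}P$ and $Q-\Pi$ have spectral norm at most~$n^{-c_0}$.
\end{lemma}
\begin{proof}
Write $a:=r-|\Sigma|$. If $Z=\{z\}$, then $A$ and $P$ split into square blocks according to the image of~$z$, and we work inside one block.
In both cases the dimension is $(1+\tO(\eta))N$, where $N:=n^{2-|Z|}q$.
The transpose $A^{\mathsf T}$ is a matrix of the same kind as~$A$, with $f$ and $f'$ interchanged.
By Lemma~\ref{lem:count}, all row and column sums of~$A$ are therefore $t^a+\tO(\eta)$.

Consider the nonnegative symmetric matrix $(AA^{\mathsf T})^{M/2}$, whose row sums are $t^{aM}+\tO(\eta)$.
If $g_0$ and $g_M$ are disjoint apart from the image of~$Z$, then embeddings of the chain contribute $(t^{aM}+\tO(\eta))/N$ to its entry $(g_0,g_M)$, by Claim~\ref{cl:chain} and Lemma~\ref{lem:count}.
This applies to all but an $O(\eta)$ fraction of the entries in each row, so it accounts for all but $\tO(\eta)$ of each row sum.
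Hence $(AA^{\mathsf T})^{M/2}$ differs from a multiple of the all-ones matrix by a symmetric matrix with absolute row sums~$\tO(\eta)$.

For a unit vector $x$ orthogonal to the all-ones vector~$\one$, Jensen's inequality now gives
\[
\|A^{\mathsf T}x\|_2^M\le\bigl\langle x,(AA^{\mathsf T})^{M/2}x\bigr\rangle=\tO(\eta),
\]
while $P^{\mathsf T}x=0$. Moreover, all entries of $(A-t^aP)^{\mathsf T}\one$ are~$\tO(\eta)$.
So $\|A-t^aP\|=\tO(\eta^{1/M})\le n^{-c_0}$.
The argument for~$Q$ is the same, with the path in place of the chain.
\end{proof}

\subsection{Self-correction}
\begin{proof}[Proof of Theorem~\ref{thm:track}]
Assume that the conclusions of Lemmas~\ref{lem:crude}--\ref{lem:count} and~\ref{lem:spec} hold for the finitely many templates that we use.
The remaining argument is deterministic, and concerns times $t\le\tau$.

Let $g$ be open. Each pair of $C_g$ is the image of~$f'$ under an embedding of some $J=J_{f,\{f'\}}$ rooted at~$g$, and $S_J=y\aut(H)/(2e_H)$ by~\eqref{eq:p}.
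By Lemma~\ref{lem:overlap}(a), each vertex outside~$g$ lies in at most $n^{-\eps+o(1)}y$ pairs of~$C_g$.
By Lemma~\ref{lem:overlap}(b), we have
\begin{equation}\label{eq:co}
|C_g\cap C_h|\le n^{-\eps+o(1)}y<\eta^2y\qquad\text{for all open }h\ne g.
\end{equation}
Lemma~\ref{lem:overlap}(b) also shows that, for all but $n^{-\eps+o(1)}y$ of these embeddings, no other copy of~$H$ yields the same pair of~$C_g$.
Each copy corresponds to $\aut(H)$ embeddings. Writing $X_{f,\Sigma}:=X_{J_{f,\Sigma}}$, we infer
\begin{equation}\label{eq:Cg}
\frac{|C_g|}{y}=\frac1{2e_H}\sum_f\sum_{f'\ne f}X_{f,\{f'\}}+O(n^{-\eps/3}),
\end{equation}
where $f$ ranges over the $2e_H$ oriented edges and $f'$ over the $r$ other edges of~$H$.

Solving the triangular system~\eqref{eq:ode} by downward induction on~$|\Sigma|$ gives
\[
X_{f,\Sigma}(t)=t^{r-|\Sigma|}-\int_0^t\sum_{\Sigma'\supseteq\Sigma}(t-s)^{|\Sigma'\setminus\Sigma|}\sum_{f'\in\Sigma'}\bigl(A_{f,f',\Sigma'}(s)\theta(s)\bigr)(g)\,ds+\tO(n^{-\eps/3}).
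\]
Substituting this into~\eqref{eq:Cg}, we obtain a linear equation for~$\theta$:
\begin{equation}\label{eq:lin}
\theta_g(t)=-\frac1{2e_H}\int_0^t\sum_{f,\Sigma}|\Sigma|(t-s)^{|\Sigma|-1}\sum_{f'\in\Sigma}\bigl(A_{f,f',\Sigma}(s)\theta(s)\bigr)(g)\,ds+\xi_g(t),
\end{equation}
where $\xi_g(t)=\tO(n^{-\eps/3})$.

To analyze it, we use two norms for time-dependent vectors.
For vectors indexed by the ordered open pairs, these are the suprema over $t\le\tau$ of the $\ell^\infty$-norm and of the $\ell^2$-norm.
For vectors indexed by the vertices we do the same, but first multiply the $\ell^2$-norm by $\sqrt{nq(t)}$.
Call a linear operator \emph{tame} if it has norm $\tO(1)$ with respect to both norms.
Call it \emph{small} if, in addition, its norm with respect to the second one is $\tO(n^{-c_0})$.
Composing a small operator with tame ones gives a small operator.
Since $O(t)$ and $q(t)$ decrease, integration over earlier times against a kernel of size $\tO(1)$ is tame.
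Since all open degrees are at most $2nq$, the map $\theta\mapsto\bar\theta$ with
\[
\bar\theta_u:=\frac1{nq}\sum_{v:\,uv\in O(t)}\theta_{uv}
\]
is tame, and so is evaluating a vertex vector at the first or second end of each open pair.

Now replace each $A_{f,f',\Sigma}(s)$ in~\eqref{eq:lin} by $s^{r-|\Sigma|}P_{f,f'}(s)$.
By Lemma~\ref{lem:spec} this changes the right-hand side by a small operator applied to~$\theta$.
Observe that
\[
\sum_{\Sigma\ni f'}|\Sigma|(t-s)^{|\Sigma|-1}s^{r-|\Sigma|}=\frac{\partial}{\partial t}\bigl((t-s)t^{r-1}\bigr),
\]
and let $K$ be the operator that integrates over $s\in[0,t]$ against this kernel.
Since $\theta_{uv}=\theta_{vu}$, each $(P_{f,f'}\theta)(u,v)$ equals $\bar\theta_u$, $\bar\theta_v$ or $(\Pi\bar\theta)_u$.
The first two values occur equally often, as $f$ runs over both orientations of each edge.
So there are constants $\beta,\beta_0\ge0$ such that
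\begin{equation}\label{eq:mean}
\theta_{uv}=-\beta(K\bar\theta)_u-\beta(K\bar\theta)_v-\beta_0(K\Pi\bar\theta)_u+\mathrm{Err},
\end{equation}
where $\mathrm{Err}$ stands for any expression of the form $(\text{small})\theta+(\text{tame})\xi$.
We apply the map $\theta\mapsto\bar\theta$ to both sides.
As $Q-\Pi$ is small and $Q$ has row sums $1+\tO(\eta)$, this gives $\bar\theta+\beta K\bar\theta+(\beta+\beta_0)K\Pi\bar\theta=\mathrm{Err}$. Therefore
\begin{equation}\label{eq:modes}
\bigl(1+(2\beta+\beta_0)K\bigr)\Pi\bar\theta=\mathrm{Err}\qquad\text{and}\qquad(1+\beta K)(1-\Pi)\bar\theta=\mathrm{Err}.
\end{equation}

The source of self-correction is that $(1+bK)^{-1}$ is tame for every constant $b\ge0$.
Indeed, suppose that $x+bKx=z$, and let $F(t):=\int_0^t(t-s)x(s)\,ds$.
Then $x=F''$ and $Kx=(t^{r-1}F)'$, so integration gives $F'+bt^{r-1}F=\int_0^tz$. Hence
\[
F(t)=\int_0^te^{-b(t^r-s^r)/r}\int_0^sz(s')\,ds'\,ds .
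\]
The exponential factor is at most one.
So $x=z-b(t^{r-1}F)'$ equals $z$ plus an integral of~$z$ over earlier times against a kernel of size~$\tO(1)$.

From~\eqref{eq:modes} we now get $\bar\theta=\mathrm{Err}$, and then \eqref{eq:mean} gives $\theta=\mathrm{Err}$.
That is, $\theta=\mathcal L\theta+\xi'$, where $\mathcal L$ is small and $\|\xi'\|_\infty=\tO(n^{-\eps/3})$.
Iterating this identity $m:=\lceil5/c_0\rceil$ times, and using the trivial bound $\|\theta\|_2\le n^3$, we arrive at
\[
\|\theta\|_\infty\le\sum_{j<m}\|\mathcal L^j\xi'\|_\infty+\|\mathcal L^m\theta\|_2=\tO(n^{-\eps/3})<\eta .
\]
Together with~\eqref{eq:co}, this shows that neither stopping condition holds at time~$\tau$.
By right-continuity we conclude $\tau=T$, which establishes (i) and~(ii).

For (iii), let $x$ be the indicator vector of~$\cP$, with both orientations of each pair.
Then $|C_h\cap\cP|/y\le\sum_{f,f'}(A_{f,f',\{f'\}}x)(h)$.
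The degree condition gives $\|Px\|_\infty\le n^{c_0}y/(nq)\le n^{c_0-\gamma}$, so that
\[
\|Px\|_2^2\le\|Px\|_\infty\|Px\|_1=O(n^{c_0-\gamma}|\cP|).
\]
By Lemma~\ref{lem:spec} it follows that $\|Ax\|_2^2=O(n^{-2c_0}|\cP|)$, which implies~(iii).

Finally, apply Lemma~\ref{lem:crude} to the paths with two edges rooted at both ends.
Any two vertices then have at most $n^{o(1)}\max\{1,nq(T)^2\}\le n^{1-\gamma/3}p$ common neighbors in $G(T)\cup O(T)$.
\end{proof}

\section{Extensions}
Lemma~\ref{lem:tail} also controls sparse sets with the same constants as in~$G_{n,\rho}$.
Indeed, fix $x\in(0,1)$ and $\delta>0$, and repeat the union bound from the proof of Theorem~\ref{thm:main} with $\lambda=1-x$ and Markov's inequality.
This shows that whp every set of
\[
k=\Bigl\lceil\frac{(2+\delta)\log(n\rho)}{(1-x+x\log x)\rho}\Bigr\rceil
\]
vertices spans at least $(x-o(1))\rho\binom k2$ edges of the final graph~$G$.
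The proof of Theorem~\ref{thm:main} also determines the order of the chromatic number: whp
\[
(1-o(1))\frac{n\rho}{2\log(n\rho)}\le\chi(G)=O\Bigl(\frac{n\rho}{\log(n\rho)}\Bigr).
\]
We expect the constant~$2$ in Theorem~\ref{thm:main} to be best possible for every strictly $2$-balanced~$H$, but we do not prove this.
A proof would have to control the edges added after time~$T$, which the upper bound can ignore.

\end{document}
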